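\documentclass[a4paper,twoside,11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[T1]{fontenc}

\newtheorem{The}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Pro}[Lem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}

\def\A{\mathbf A}
\def\G{\mathbf G}
\def\Z{\mathbf Z}
\def\cO{\mathcal O}
\def\cY{\mathcal Y}
\def\cN{\mathcal N}
\def\cL{\mathcal L}
\def\fa{\mathfrak a}
\def\fm{\mathfrak m}
\def\fp{\mathfrak p}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ord}{ord}

\title[The Nash map for resolutions by stacks]{Bijectiveness of the Nash map in all dimensions for resolutions by quotient stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every quasi-projective variety of characteristic zero has a resolution by a smooth quotient stack whose exceptional divisors correspond bijectively to the Nash components of the arc space. Properness of the resolution is replaced here by the lifting of arcs. These divisors appear on every such resolution, so for resolutions by stacks Nash's question has a positive answer in every dimension.
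\end{abstract}

\maketitle

\section*{Introduction}

Nash \cite{Nash} proved that the arcs centered in the singular locus of a variety $X$ form finitely many irreducible families, the {\em Nash components}. Each of them defines an {\em essential divisor}, one which appears on every resolution of $X$. He asked whether all essential divisors arise in this way.

The answer is positive for toric varieties, by work of Ishii and Koll\'ar \cite{IK} and of Ishii \cite{Ishii}, and for quasi-ordinary hypersurfaces, by work of Gonz\'alez P\'erez \cite{GP}. For surfaces, Fern\'andez de Bobadilla and Pe Pereira proved that the Nash components correspond to the exceptional curves of the minimal resolution \cite{FP}. In every dimension greater than two the answer is negative, by the examples of Ishii and Koll\'ar \cite{IK}, de Fernex \cite{dF}, and Johnson and Koll\'ar \cite{JK}.

These examples left the problem of characterizing the image of the Nash map in terms of resolutions. The image contains the non-uniruled exceptional divisors, by Lejeune-Jalabert and Reguera \cite{LR}, and more generally the exceptional divisors of a minimal model, by de Fernex and Docampo \cite{dFD}. In general it contains other divisors too. From the other side, de Fernex noticed that the set of essential divisors can shrink when analytic resolutions are admitted \cite{dF}, and Johnson and Koll\'ar proposed a further revision of this set \cite{JK}.

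In this paper we characterize the image in all dimensions, by admitting resolutions by algebraic stacks. A {\em stacky resolution} of $X$ is a smooth algebraic stack of finite type over $X$ which is isomorphic to $X$ over the smooth locus, and to which all geometric arcs not contained in $\Sing(X)$ can be lifted. A separated scheme with these properties is a resolution in the usual sense. Our main result, Theorem \ref{main}, says that {\em $X$ has a stacky resolution whose exceptional locus is a divisor with exactly one irreducible component for each Nash component}. This resolution is minimal, in the sense that its exceptional divisors appear on all the others. It follows that {\em the Nash map is a bijection onto the set of divisors which appear on every stacky resolution} (Corollary \ref{bij}). Both results hold for pairs $(X,B)$, in the sense of Petrov \cite{Petrov}.

The stack that we construct is a quotient $[W/G]$, so the result can also be stated for varieties. The group $G=\G_a^r\rtimes\G_m$ is solvable, and $W$ is a smooth equivariant partial compactification of $(X-\Sing(X))\times G$ which maps to $X$. The arcs lift to $W$, and the boundary divisors of $W$ correspond to the Nash components. One consequence, which involves neither groups nor stacks, is that a covariant tensor on the smooth locus extends to an ordinary resolution as soon as it has no poles along the divisors in the image of the Nash map (Corollary \ref{tensor}).

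The proof has three parts. First, we use affine modifications to show that factoring through a smooth variety whose exceptional divisors are all of Nash type is a condition in codimension one (Proposition \ref{purity}). Next, an induction based on Reguera's curve selection lemma \cite{Reguera} shows that each geometric arc factors through such a variety (Theorem \ref{single}). This step needs finite extensions of the function fields of the exceptional divisors. The need for such an extension, of degree two, is already visible in the examples of \cite{JK}. Because the extensions may ramify, it is not clear that finitely many varieties suffice for all arcs. We prove that they do (Theorem \ref{uniform}) by using Jung's method to reach a quasi-ordinary situation, where the ramification can be absorbed by norm forms.

Several ideas come from earlier work. Wedges were introduced in this problem by Lejeune-Jalabert \cite{LJ}. Satriano and Usatine used smooth Artin stacks to obtain crepant resolutions of log terminal singularities \cite{SU}. Our lifting condition is modelled on weak N\'eron models, whose analogy with the Nash problem is discussed by Loeser and Sebag \cite{LS}. Lemma \ref{tube} is a form of Newton's method, in the tradition of Elkik \cite{Elkik} and Popescu \cite{Popescu}, and Drinfeld has used that method to construct smooth groupoids in the study of arc spaces \cite{Drinfeld}.

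\section{Basic definitions on arcs and stacky resolutions} \label{defs}

We work over an algebraically closed field $k$ of characteristic zero. Let $X$ be an irreducible quasi-projective variety of dimension $d\geq 1$, and let $B\subsetneq X$ be a closed subset containing $\Sing(X)$. By Hironaka's theorem \cite{Hironaka} we can fix an ideal sheaf $\fa$ with zero set $B$ whose blow-up $\phi:Y\rightarrow X$ is smooth, with $\phi^{-1}(B)$ a simple normal crossing divisor. If $h$ is a function on a scheme $Z$, we write $Z_h$ for the open set $h\neq 0$.

An {\em arc} of a $k$-scheme $Z$ is a $k$-morphism $\alpha:\Spec R\rightarrow Z$, where $R\cong K[[t]]$ is a complete discrete valuation ring containing $k$. Its {\em center} is the image of the closed point. The arc is {\em geometric} if the residue field $K$ is algebraically closed. An {\em extension} of $\alpha$ is the arc obtained from an injective local homomorphism $R\rightarrow R'$ of such rings. It is {\em unramified} if a uniformizer of $R$ is a uniformizer of $R'$; the residue field extension is arbitrary.

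If $Z$ is a scheme over $X$, an arc of $Z$ is {\em admissible} if its generic point does not map to $B$. The induced arc of $X$ then lifts uniquely to $Y$, and we denote the center of the lift by $c_Y(\alpha)$.

Let $X_\infty$ be the arc space of $X$. For an irreducible component $E$ of $\phi^{-1}(B)$, let $N_E\subset X_\infty$ be the closure of the image of the set of arcs of $Y$ centered in $E$. It is irreducible, and its generic point $\alpha_E$ is an unramified extension of the arc $\Spec\widehat{\cO}_{Y,E}\rightarrow X$. The set of arcs of $X$ centered in $B$ is the union of the $N_E$. Its irreducible components, which are the maximal sets among the $N_E$, are the {\em Nash components} of $(X,B)$; see \cite{Nash}, \cite{IK} and \cite[\S 1]{GP}. If $N_E$ is one of them, we call $E$ a {\em Nash divisor} and $\ord_E$ a {\em Nash valuation}. The {\em Nash map} is the injection $N_E\mapsto\ord_E$.

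We shall use the following two results.

\medskip
\noindent{\bf Curve selection lemma} (\cite[Corollary 4.8]{Reguera}). {\em If $N_E\subsetneq N_F$, there are a field $K$ and a morphism $\Phi:\Spec K[[s,t]]\rightarrow X$ whose special arc $s=0$ defines the point $\alpha_E$, and whose generic arc $\Spec K((s))[[t]]\rightarrow X$ defines a point of $N_F-N_E$.}

\medskip
\noindent{\bf Popescu's theorem} (\cite{Popescu}). {\em If $A\rightarrow R$ is a regular homomorphism of Noetherian rings, then $R$ is a filtered colimit of smooth $A$-algebras.}

\medskip
In the first statement we may replace $K$ by its algebraic closure. In characteristic zero the second one applies to unramified extensions of discrete valuation rings, and to $k[s,t]\rightarrow K[[s,t]]$.

\begin{Def} \label{res}
A {\em stacky resolution} of $(X,B)$ is a morphism $\pi:\cY\rightarrow X$ from a smooth irreducible algebraic stack of finite type over $k$, such that $\pi$ is an isomorphism over $X-B$ and every admissible geometric arc of $X$ lifts to $\cY$.
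\end{Def}

If $\cY$ is a separated scheme, the lifting condition is equivalent to the properness of $\pi$. Indeed, a point at infinity of a relative compactification would be the center of an admissible arc which does not lift.

Let $\mathcal Z$ be an irreducible component of $\pi^{-1}(B)$. Choose a smooth atlas $W\rightarrow\cY$ and a component $Z$ of the preimage of $\mathcal Z$. The order of vanishing along $Z$ restricts to a valuation $\ord_{\mathcal Z}$ of $k(X)$, which does not depend on these choices. We say that a valuation {\em appears} on $\cY$ if it is one of the $\ord_{\mathcal Z}$.

\begin{Pro} \label{easy}
Every Nash valuation appears on every stacky resolution of $(X,B)$.
\end{Pro}
{\em Proof.} This is Nash's argument. Let $E$ be a Nash divisor and $W\rightarrow\cY$ a smooth atlas of finite type. Geometric arcs of $\cY$ lift to $W$ by Hensel's lemma. Hence $\alpha_E$ is the image of an arc of $W$ centered in some component $Z$ of the preimage of $B$. Since $W$ is smooth, the arcs centered in $Z$ form an irreducible set, whose generic point $\gamma$ defines the order of vanishing along $Z$. The image of $\gamma$ in $X_\infty$ is centered in $B$ and specializes to $\alpha_E$. It is therefore equal to $\alpha_E$. $\Box$

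\section{Basic notations on charts and good arcs}

A {\em chart} is a morphism $U\rightarrow X$, where $U$ is a finite disjoint union of smooth quasi-projective varieties of arbitrary dimensions, such that the set-theoretic preimage $D_U$ of $B$ is a divisor, possibly empty. We call $D_U$ the {\em boundary}. The completed local rings at its generic points define admissible arcs, the {\em boundary arcs} of $U$. A chart need not dominate $X$, and in general it does not factor through $Y$.

Let $Y^\circ\subset Y$ be the complement of those components of $\phi^{-1}(B)$ which are not Nash divisors. A chart is {\em minimal} if $c_Y(\alpha)\in Y^\circ$ for each of its boundary arcs $\alpha$. For instance, $Y^\circ$ is a minimal chart. Open subsets and finite disjoint unions of minimal charts are minimal.

An admissible arc is {\em good} if the arc of $X$ which it induces lifts to a minimal chart. It is {\em potentially good} if it has a good unramified extension.

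\begin{Lem} \label{field}
Let $\alpha$ be a potentially good arc with residue field $K$. There is a finite extension $L$ of $K$ such that every extension of $\alpha$ whose residue field contains a copy of $L$ over $K$ is good. In particular, all extensions of $\alpha$ are potentially good, and $\alpha$ is good if it is geometric.
\end{Lem}
{\em Proof.} Let $R$ be the ring of $\alpha$. For some minimal chart $U$, the $R$-scheme $U\times_X\Spec R$ has a point with values in an unramified extension of $R$. By Popescu's theorem it has a point with values in a smooth $R$-algebra $A$ whose special fiber is not empty. Let $L$ be the residue field of a closed point of that fiber. If $R\rightarrow R'$ is an extension as in the statement, Hensel's lemma gives an $R$-homomorphism $A\rightarrow R'$. $\Box$

We call such a field $L$ a {\em splitting field} of $\alpha$.

As an illustration, take for $X$ the threefold $xy=z^2-u^5$, and for $B$ the origin. By \cite{JK} it has two essential divisors $E_1$ and $E_2$, obtained by two successive point blow-ups, and only $E_1$ is a Nash divisor. The formulas
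\[
u=s^2+av,\quad x=ua,\quad z=u(s^3+aw),\quad y=u\,\frac{(s^3+aw)^2-u^3}{a}
\]
define a morphism $\A^4\rightarrow X$. The preimage of the origin is the irreducible divisor $s^2+av=0$, which induces $\ord_{E_1}$, so this is a minimal chart. The arc $\alpha_{E_2}$ has $\ord x=\ord z=2$ and $\ord u=1$. It lifts to this chart, by setting $(a,s,v,w)=(x/u,0,u^2/x,z/x)$. Thus it is good, although $E_2$ is essential.

\section{Affine tubes: equivariant models and purity} \label{tubes}

The next lemma replaces the divisor $h=0$ of a possibly singular variety by a smooth tube around a given smooth subvariety.

\begin{Lem} \label{tube}
Let $Z$ be an irreducible variety, $h\neq 0$ a regular function on $Z$, and $U\subset Z$ a smooth closed subscheme. Suppose that $U_h$ is dense in $U$, that $Z$ is smooth along $U_h$, and that the conormal bundle $\cN$ of $U_h$ extends to a vector bundle $\cL$ on $U$. For every large integer $M$ there are an irreducible variety $T$ and an affine morphism $T\rightarrow Z$ such that:
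\begin{enumerate}
\item[i.] $T_h=Z_h$, and $U\subset Z$ lifts to a closed immersion $U\subset T$;
\item[ii.] $T$ is smooth along $h=0$;
\item[iii.] the subscheme $h^M=0$ of $T$ maps to the subscheme $h^M=0$ of $U$, and is a Zariski locally trivial bundle of affine spaces over it.
\end{enumerate}
\end{Lem}
{\em Proof.} Let $I$ be the ideal of $U$, let $j:U_h\rightarrow Z$ be the inclusion, and let $I'$ be the kernel of $I\rightarrow j_*\cN$. After multiplying $\cL\subset j_*\cN$ by a power of $h$, we may assume that it lies in the image of $I$. Let $J\subset I$ be its preimage. Over $Z_h$ we have $I'=I^2$ and $J=I$. Hence there is $a\geq 0$ with $h^aI'\subset I^2$ and $h^aI\subset J$. For $M\geq 2a+2$ put $N=M+a+1$ and
\begin{equation} \label{T}
T=\Spec_Z\,\cO_Z[h^{-M}I,\;h^{-N}J].
\end{equation}
The new generators vanish on $U_h$, which gives i.

The other assertions are local on $Z$. Write $Z=\Spec A$, $U=\Spec C$ and $T=\Spec A'$, and assume that $g_1,\dots,g_c\in J$ map to a basis of $\cL$. Then $U$ has pure dimension $\dim Z-c$. We have
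\[
h^{-M}I\subset h\cdot h^{-N}J\subset hA',\qquad h^{-N}I'\subset h^{M-2a-1}(h^{-M}I)^2\subset hA'.
\]
Since $J=(g_1,\dots,g_c)+I'$, the $A$-algebra $A'/hA'$ is generated by the elements $h^{-N}g_i$.

The inclusion $I\subset h^MA'$ gives a homomorphism $C\rightarrow A'/h^MA'$. Since $C$ is smooth, it lifts to the $h$-adic completion $\widehat{A'}$. The lift sends $h$ to a unit multiple of $h$, because $M\geq 2$. Let $P$ be the $h$-adic completion of $C[w_1,\dots,w_c]$. Sending $w_i$ to $h^{-N}g_i$ defines $\theta:P\rightarrow\widehat{A'}$, which is surjective modulo $h$ and therefore surjective.

The ring $P$ is regular, so it is a finite product of domains. Each component of $\Spec P$ contains a point $(y,0)$, where $y$ is a closed point of $U$ with $h(y)=0$. This point corresponds under $\theta$ to $y\in U\subset T$. The local rings of $P$ and $\widehat{A'}$ at these points both have dimension $\dim Z$, and the first one is a domain. Hence $\ker\theta$ vanishes at $(y,0)$, and so on the whole component. Thus $\theta$ is an isomorphism. This proves ii. Modulo $h^M$ it is an isomorphism of $A$-algebras $(C/h^M)[w]\cong A'/h^M$, which proves iii. $\Box$

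The hypothesis on $\cN$ is easy to arrange. Let $U'$ be an affine open subset of a smooth affine scheme $U$. The map $K_0(U)\rightarrow K_0(U')$ is surjective, and bundles on $U'$ with the same class are stably isomorphic. So for every vector bundle $\cN$ on $U'$,
\begin{equation} \label{stable}
\cN\oplus\cO^m \mbox{ extends to a vector bundle on } U \mbox{ for } m\gg 0.
\end{equation}
Replacing $Z$ by $Z\times\A^m$ and $U$ by $U\times\{0\}$ adds $\cO^m$ to the conormal bundle.

\begin{Pro} \label{model}
Let $U$ be an affine chart. There are a group $G=\G_a^r\rtimes\G_m$ and an irreducible chart $W$, quasi-affine over $X$, with an action of $G$ over $X$, such that:
\begin{enumerate}
\item[i.] $W-D_W$ is the trivial $G$-torsor over $X-B$;
\item[ii.] every arc of $X$ which lifts to $U$ lifts to $W$;
\item[iii.] the boundary arcs of $W$ and of $U$ are in bijection, and corresponding arcs have the same center on $Y$ and the same order along $\fa$.
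\end{enumerate}
In particular, $W$ is minimal if $U$ is.
\end{Pro}
{\em Proof.} Let $\widetilde U=\Spec_U\bigoplus_{j\in\Z}\cO_U(jD_U)$, with $D_U$ reduced. This is a $\G_m$-torsor over $U$. It carries a function $z$ of weight one whose zero scheme is the preimage of $D_U$, and $\widetilde U_z=(U-D_U)\times\G_m$. Embed the affine scheme $\widetilde U$ equivariantly as a closed subscheme of a representation $V$ of $\G_m$. Together with the map to $X$ and the function $z$, this gives a closed immersion
\[
\widetilde U\subset Z:=X\times V\times\A^1 .
\]
The variety $Z$ is smooth along $\widetilde U_z$. The conormal bundle of $\widetilde U_z$ is equivariant, so it comes from the affine scheme $U-D_U$. By (\ref{stable}), after adding a trivial representation to $V$, it extends to an equivariant bundle on $\widetilde U$. Choose $e$ with $z^e\in\fa\cO_{\widetilde U}$, and apply Lemma \ref{tube} with $h=z$ and $M>e$.

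By Lemma \ref{tube}.iii the divisor $z=0$ of $T$ maps into $B$, and $z^e\in\fa\cO_T+z^M\cO_T$. Hence $z^e\in\fa\cO_T$ near this divisor. It follows that the rest of the preimage of $B$, namely $B\times V\times\G_m$, is closed in $T$. Let $W$ be its complement. Then $W$ is a chart with boundary $z=0$, and $W_z=(X-B)\times V\times\G_m$. It contains $\widetilde U$, to which all arcs of $U$ lift. This proves ii.

The sheaves $I$ and $J$ in (\ref{T}) are $\G_m$-stable, so $\G_m$ acts on $T$. The translations $v\mapsto v+z^Nb$, for $b\in V$, are the identity modulo $z^N$, so they also preserve the algebra (\ref{T}). We obtain an action of a semidirect product $G=V\rtimes\G_m$ on $W$, given on $W_z$ by
\[
(b,\lambda)\cdot(x,v,z)=(x,\;\lambda\cdot v+(\lambda z)^Nb,\;\lambda z).
\]
It is simply transitive on $V\times\G_m$, which proves i.

The subscheme $z^M=0$ of $W$ maps onto the subscheme $MD_U$ of $U$ by a smooth $X$-morphism with geometrically irreducible fibers. This gives a bijection between generic points. Let $(R,\fm)$ and $(R',\fm')$ be the local rings of $U$ and $W$ at corresponding points. We have a homomorphism $R/\fm^M\rightarrow R'/\fm'^M$ over $X$ which preserves uniformizers. Let $a_0,\dots,a_l$ be local generators of $\fa$, where $a_0$ has the smallest order in $R$. This order is at most $e<M$. Hence $a_0$ has the same order in $R'$, each $a_j/a_0$ belongs to $R'$, and its residue is the image of its residue in $R$. Since $Y$ is the blow-up of $\fa$, the two centers on $Y$ agree. $\Box$

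\begin{Pro} \label{regular}
Let $U$ be an affine chart, $U_0$ an irreducible chart, and $g:U\dashrightarrow U_0$ a rational map over $X$ which is defined at the generic points of $D_U$. Then $U\rightarrow X$ factors through an irreducible chart $U_1$ with the following property: the generic points of $D_{U_1}$ lie in an open set which is isomorphic over $X$ to an open subset of $U_0\times\A^r$, for some $r$. In particular, $U_1$ is minimal if $U_0$ is.
\end{Pro}
{\em Proof.} Replace $U_0$ by an affine open subset containing the images of the generic points of $U$ and of $D_U$. Choose a function $h$ on $U$, vanishing at none of these generic points, such that $g$ is defined on $U_h$. Embed $U$ as a closed subscheme of $\A^r$, with $h$ as first coordinate. Let $y_1,\dots,y_l$ generate the algebra $\cO(U_0)$, and choose $c$ such that the functions $h^cg^*y_j$ are regular on $U$.

The functions $h^cy_j$ define a closed immersion of $U_0\times\A^r_h$ in $X\times\A^r_h\times\A^l$. Let $Z$ be the closure of its image in $X\times\A^r\times\A^l$. Then $Z_h=U_0\times\A^r_h$ is smooth, and the functions $h^cg^*y_j$ define a closed immersion $U\subset Z$ over $X$. By (\ref{stable}), after increasing $r$, Lemma \ref{tube} applies. It gives a smooth variety $T\supset U$ with $T_h=Z_h$.

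The preimage of $B$ in $T$ might not be a divisor. To correct this, apply Lemma \ref{tube} again, to $U\subset T$, and call the result $U_1$. Let $H\subset T$ be the closure of $D_{U_0}\times\A^r_h$. It is a divisor which maps into $B$, and it contains $D_U$ because $D_U\cap U_h$ is dense in $D_U$.

We claim that $B$ and $H$ have the same preimage in $U_1$. This is clear where $h\neq0$. A point of $U_1$ with $h=0$ maps into $U\subset T$, so if it lies over $B$ it maps into $D_U\subset H$. This proves the claim, and hence $U_1$ is a chart. Finally, each component of the divisor $h=0$ of $U_1$ maps onto a component of the divisor $h=0$ of $U$, so it is not contained in $D_{U_1}$. $\Box$

\begin{Lem} \label{approx}
Let $R$ be a regular domain and $\psi:\Spec R\rightarrow X$ a morphism whose image is not contained in $B$. Let $\fp_1,\dots,\fp_q$ be primes of height one such that the arcs $\Spec\widehat R_{\fp_i}\rightarrow X$ are good. Then there are an irreducible minimal chart $W$ and a rational map $\Spec R\dashrightarrow W$ over $X$ which is defined at every $\fp_i$.
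\end{Lem}
{\em Proof.} The $q$ arcs lift to one affine minimal chart. Let $W$ be obtained from it by Proposition \ref{model}. Write $F$ and $F_i$ for the fraction fields of $R$ and $\widehat R_{\fp_i}$. By Proposition \ref{model}.i, the $F_i$-points of $W$ over $\psi$ are identified with $G(F_i)$. Those which extend to $\widehat R_{\fp_i}$ form a nonempty subset, open for the valuation topology. As a variety $G$ is $\A^r\times\G_m$, so by weak approximation some element of $G(F)$ belongs to all these subsets. It is the required rational map. $\Box$

\begin{Pro} \label{purity}
If the boundary arcs of an affine chart $U$ are good, then $U\rightarrow X$ factors through a minimal chart.
\end{Pro}
{\em Proof.} Apply Lemma \ref{approx} and then Proposition \ref{regular} to each connected component of $U$. $\Box$

\section{The lifting problem, the case of a single arc}

\begin{Lem} \label{wedge}
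Let $K$ be algebraically closed, $R=K[[s,t]]$, and $\Phi:\Spec R\rightarrow X$ a morphism whose special arc $\alpha$, given by $s=0$, is admissible. Suppose that $\Phi^{-1}(B)$ is a curve, and that $\Spec\widehat R_{\fp}\rightarrow X$ is potentially good for every branch $\fp$ of this curve. Then $\alpha$ is good.
\end{Lem}
{\em Proof.} No branch is $s=0$, so the residue fields of the branches are finite extensions of $K((s))$. The same holds for splitting fields of the corresponding arcs. By Puiseux's theorem, for a suitable $n$ all these fields embed in the Galois extension $K((s^{1/n}))$. Replace $R$ by $K[[s^{1/n},t]]$, which does not change $\alpha$. By Lemma \ref{field} the arcs of all the branches are now good.

Let $u$ be a reduced equation of $\Phi^{-1}(B)$. By Lemma \ref{approx} there are an element $h\in R$ prime to $u$, an irreducible minimal chart $W$, and an $X$-morphism $g:\Spec R_h\rightarrow W$. For some $e$ we have
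\begin{equation} \label{relations}
u^e\in\fa R\subset uR,\qquad s^e,t^e\in uR+hR .
\end{equation}
By Popescu's theorem, $\Phi$, $u$, $h$, $g$ and the relations (\ref{relations}) descend to a smooth $k[s,t]$-algebra $C$ mapping to $R$. We may take $C$ to be a domain. Then $U=\Spec C$ is a chart with boundary $u=0$. The locus $u=h=0$ lies in $s=t=0$, which has codimension two. Hence $g$ is defined at the generic points of $D_U$. By Proposition \ref{regular}, $U\rightarrow X$ factors through a minimal chart, and so does $\alpha$. $\Box$

\begin{Lem} \label{move}
If the boundary arcs of a chart $U$ are potentially good, then all admissible arcs of $U$ are potentially good.
\end{Lem}
{\em Proof.} Let $\alpha:\Spec K[[t]]\rightarrow U$ be admissible. Since $U-D_U$ is a minimal chart, we may assume that $\alpha$ is centered in $D_U$. Choose \'etale coordinates $x_1,\dots,x_m$ near the center. Let $\gamma_1,\dots,\gamma_m$ be indeterminates, and $K'$ an algebraic closure of $K(\gamma)$. There is a unique $\Phi:\Spec K'[[s,t]]\rightarrow U$ with special arc $\alpha_{K'}$ and with
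\[
\Phi^*x_j=\alpha^*x_j+s\gamma_j .
\]
The homomorphisms
\[
k[x]\longrightarrow K[[s,t]][\gamma][1/s]\longrightarrow K'[[s,t]][1/s]
\]
are flat. For the first one, the middle ring is a polynomial ring over $K[[s,t]][1/s]$ in the elements $\Phi^*x_j$. For the second one, $K[[s,t]][\gamma]_{(s,t)}\rightarrow K'[[s,t]]$ is a local homomorphism of regular local rings with a common regular system of parameters.

So $\Phi$ is flat away from $s=0$, and each branch of the curve $\Phi^{-1}(D_U)$ maps to a generic point of $D_U$. The arc of such a branch is an extension of a boundary arc, hence potentially good. By Lemma \ref{wedge}, $\alpha_{K'}$ is good. $\Box$

\begin{The} \label{single}
Every admissible arc of $X$ is potentially good.
\end{The}
{\em Proof.} Call a component $E$ of $\phi^{-1}(B)$ {\em bad} if its boundary arc is not potentially good. Apply Lemma \ref{move} to the complement in $Y$ of the bad components. It shows that an admissible arc $\beta$ is potentially good whenever $c_Y(\beta)$ lies on no bad component. So it suffices to prove that there are none.

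Suppose that there are. Among the bad components with the least value of $\ord_E(\fa)$, choose $E$ with $N_E$ maximal. It is not a Nash divisor, since the boundary arc of a Nash divisor lifts to $Y^\circ$. Hence $N_E\subsetneq N_F$ for some $F$. Let $\Phi$ be given by the curve selection lemma, over an algebraically closed field. The set $\Phi^{-1}(B)$ is a curve having $t=0$ as a branch. For each branch $\fp$, let $\beta_\fp$ be its arc and $m_\fp\geq1$ the order of $\fa$ along it. Restriction to $s=0$ gives
\[
\sum_\fp m_\fp\leq\ord_E(\fa).
\]

Let $E'$ be a component of $\phi^{-1}(B)$ containing $c_Y(\beta_\fp)$, so that $\ord_{E'}(\fa)\leq m_\fp$. If $\fp\neq(t)$, then $m_\fp<\ord_E(\fa)$, and $E'$ is not bad. If $\fp=(t)$, then $\beta_\fp$ is the generic arc of $\Phi$. It belongs to $N_{E'}-N_E$ and specializes to $\alpha_E$, so $N_E\subsetneq N_{E'}$. Since $\ord_{E'}(\fa)\leq\ord_E(\fa)$, again $E'$ is not bad.

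Thus all the $\beta_\fp$ are potentially good. By Lemma \ref{wedge} the special arc of $\Phi$ is good. It is an unramified extension of the boundary arc of $E$, which is a contradiction. $\Box$

\section{The lifting problem for all arcs: Jung's method and norms}

We now prove that one minimal chart suffices for all geometric arcs. The first step is to replace all the splitting fields by a root of a single function.

\begin{Lem} \label{jung}
There are an integer $n\geq2$, a chart $U$, and a regular function $t$ on $U$, vanishing identically on no component, such that:
\begin{enumerate}
\item[a.] every admissible geometric arc of $X$ lifts to an arc of $U$ along which $t$ is a uniformizer;
\item[b.] an admissible arc of $U$ is good if, along it, $t$ is a unit whose residue is an $n$-th power.
\end{enumerate}
\end{Lem}
{\em Proof.} At each closed point of $Y$, choose local coordinates whose last axis is not contained in $D_Y$. In this way we cover $Y$ by finitely many open sets $Y'$, each with a smooth morphism $p:Y'\rightarrow S=\A^{d-1}$ which is quasi-finite on $D_{Y'}$. It is enough to treat the arcs which lift to one $Y'$. At the end we take the disjoint union of the charts and a common multiple of the integers $n$.

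The splitting fields of the boundary arcs of $Y'$ exist by Theorem \ref{single}, and are finite over $k(S)$. Embed them in a finite Galois extension $L$ of $k(S)$, and let $n\geq2$ be a multiple of its degree. Let $S_1\rightarrow S$ be a sequence of blow-ups with smooth centers such that the normalization of $S_1$ in $L$ is \'etale outside a simple normal crossing divisor. We apply the Jung--Abhyankar theorem to this quasi-ordinary covering (see \cite[XIII, 5.2]{SGA}). It gives an affine scheme $S_2$, a surjective \'etale morphism $S_2\rightarrow S_1$, and \'etale coordinates $s_1,\dots,s_{d-1}$ on $S_2$, with the following property. For each component $S'$ of $S_2$, the field $k(S')(s_1^{1/n},\dots,s_{d-1}^{1/n})$ contains a copy of $L$ over $k(S)$.

For $a\in\{0,\dots,n-1\}^{d-1}$, pull back $S_2\rightarrow\A^{d-1}$ by the dominant morphism
\[
\A^d\rightarrow\A^{d-1},\qquad(t,\sigma_1,\dots,\sigma_{d-1})\mapsto(t^{a_1}\sigma_1^n,\dots,t^{a_{d-1}}\sigma_{d-1}^n).
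\]
Let $S_3$ be the disjoint union of these pull-backs, which are \'etale over $\A^d$. Put $U=Y'\times_SS_3$. It is smooth of relative dimension one over $S_3$, and the preimage of $D_{Y'}$ is quasi-finite over $S_3$. So $U$ is a chart.

Let $\alpha:\Spec K[[t]]\rightarrow Y'$ be a geometric arc. The arc $p\circ\alpha$ lifts to $S_1$, because each blow-up is proper and its fibers are projective spaces. It then lifts to $S_2$ by Hensel's lemma. Every element of $K[[t]]$ has the form $t^a\sigma^n$ with $0\leq a<n$. So the arc lifts to $S_3$ in such a way that the function $t$ pulls back to the parameter $t$. This proves a.

Let $S_4$ be obtained from $S_3$ by adjoining an invertible $n$-th root of $t$, and put $U_4=Y'\times_SS_4$. Each component of $S_4$ dominates a component of $S_2$, and the $s_j$ are $n$-th powers on it. So its function field contains $L$. By quasi-finiteness, a component $D$ of $D_{U_4}$ dominates a component of $S_4$. It therefore dominates $S$, and hence a component $E$ of $D_{Y'}$. Since $L$ is normal over $k(S)$, the inclusion $k(E)\subset k(D)$ extends to the splitting field of the boundary arc of $E$. By Lemma \ref{field}, the boundary arcs of $U_4$ are good. By Proposition \ref{purity}, applied to affine open subsets, all admissible arcs of $U_4$ are good. An arc as in b lifts to $U_4$ by Hensel's lemma, which proves b. $\Box$

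\begin{The} \label{uniform}
There is a minimal chart to which every admissible geometric arc of $X$ lifts.
\end{The}
{\em Proof.} Take $U$, $t$ and $n$ as in Lemma \ref{jung}. Replace $U$ by a log resolution of $D_U\cup\{t=0\}$ which is an isomorphism outside this divisor. Properties a and b are preserved. If $t$ is a uniformizer along an arc, the center of the arc lies on exactly one component of the divisor of $t$, and that component has multiplicity one. So all such arcs factor through finitely many affine open sets $U'$ with the following properties: there are \'etale coordinates $(t,e_1,\dots,e_m):U'\rightarrow\A^{m+1}$, the boundary is contained in $te_1\cdots e_m=0$, and the divisor $Z=\{t=0\}$ is irreducible.

Fix one $U'$. We shall construct a chart $U''$ with good boundary arcs and an $X$-morphism $U''\rightarrow U'$, such that every geometric arc of $U'$ with uniformizer $t$ lifts to $U''$. The theorem then follows from Proposition \ref{purity}, applied to finite affine covers of the charts $U''$.

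The arc $\Spec\widehat\cO_{U',Z}\rightarrow X$ is admissible, so it has a splitting field $L$ by Theorem \ref{single}. Let $Z'$ be a projective resolution of the normalization of $Z$ in $L(e_1^{1/n},\dots,e_m^{1/n})$. Then $Z'\rightarrow Z$ is surjective, and $e_i=\rho_i^n$ for nonzero regular functions $\rho_i$ on $Z'$. Put $P=Z'\times\A^1\times\A^{mn}$, with coordinates $t$ and $a_{ij}$ on the last two factors. Let $\tau^n=t$, and define
\[
b_i(\tau)=\rho_i+\sum_{j=1}^na_{ij}\tau^j,\qquad N_i=\prod_{\zeta^n=1}b_i(\zeta\tau).
\]
The norms $N_i$ are regular functions on $P$, and $N_i\equiv\rho_i^n$ modulo $t$.

Pull back $U'\rightarrow\A^{m+1}$ by the map $(t,N_1,\dots,N_m):P\rightarrow\A^{m+1}$. The result is \'etale and separated over $P$. Over the divisor $t=0$ of $P$ it has a section, given by $Z'\rightarrow Z$. The image of this section is open and closed in the preimage of that divisor. Remove the rest of this preimage, and call the resulting scheme $U''$. It is a chart, and its boundary is contained in $tN_1\cdots N_m=0$.

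We check that the boundary arcs of $U''$ are good. The divisor $t=0$ of $U''$ is $Z'\times\A^{mn}$. It dominates $Z$ and its function field contains $L$, so its arc is good by Lemma \ref{field}. Next consider $N_i=0$. It has no component in $t=0$, since $\rho_i\neq0$. Its preimage in the \'etale covering $\tau^n=t$ of $P_t$ is the union of the $n$ hypersurfaces $b_i(\zeta\tau)=0$. These are irreducible and distinct, because their equations are of degree one in the $a_{ij}$, with the same nonzero constant term and with different invertible coefficients of $a_{i1}$. The Galois group permutes them simply transitively, so the covering splits over the generic point of $N_i=0$. Thus $t$ is a nonzero $n$-th power in the function field of every component of $N_i=0$ in $U''$. The corresponding arcs are good by Lemma \ref{jung}.b.

Finally, let $\alpha:\Spec K[[t]]\rightarrow U'$ be a geometric arc with $\alpha^*t=t$. Lift its center to a point $y\in Z'(K)$. For each $i$ there is $\beta_i\in K[[\tau]]$ with norm $\alpha^*e_i$ and with $\beta_i(0)=\rho_i(y)$. Indeed, if $\alpha^*e_i$ is a unit, take its $n$-th root in $K[[t]]$ with constant term $\rho_i(y)$. If it has order $c>0$, then $\rho_i(y)=0$ and we take $\tau^c$ times a suitable unit of $K[[t]]$. If it is zero, take $\beta_i=0$. We can write
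\[
\beta_i=\rho_i(y)+\sum_{j=1}^na_{ij}(t)\tau^j,\qquad a_{ij}(t)\in K[[t]].
\]
The constant arc $y$ and the series $t$ and $a_{ij}(t)$ define an arc of $P$ with the same image in $\A^{m+1}$ as $\alpha$. The resulting arc of the fiber product is centered on the section, so it is an arc of $U''$. $\Box$

\section{Nash problem for stacky resolutions}

\begin{The} \label{main}
Let $X$ be an irreducible quasi-projective variety over an algebraically closed field of characteristic zero, and let $B\subsetneq X$ be a closed subset containing $\Sing(X)$. There are a group $G=\G_a^r\rtimes\G_m$, a smooth irreducible $G$-variety $W$, and an invariant quasi-affine morphism $f:W\rightarrow X$, such that:
\begin{enumerate}
\item[i.] over $X-B$, the morphism $f$ is a trivial $G$-torsor;
\item[ii.] every admissible geometric arc of $X$ lifts to $W$;
\item[iii.] $f^{-1}(B)$ is a divisor, and $D\mapsto\ord_D|_{k(X)}$ is a bijection from the set of its irreducible components onto the set of Nash valuations of $(X,B)$.
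\end{enumerate}
Thus $[W/G]\rightarrow X$ is a stacky resolution with exactly one exceptional divisor for each Nash component.
\end{The}
{\em Proof.} Let $U$ be the chart of Theorem \ref{uniform}. Replacing it by the disjoint union of a finite affine cover, we may assume that it is affine. Since $U$ is minimal, the rational map $U\dashrightarrow Y^\circ$ is defined at the generic points of $D_U$. Let $U_1$ be given by Proposition \ref{regular} with $U_0=Y^\circ$. Near their generic points, the components of $D_{U_1}$ are divisors $E\times\A^r$ of $Y^\circ\times\A^r$, for pairwise distinct Nash divisors $E$. So they induce pairwise distinct Nash valuations.

By Jouanolou's lemma \cite[Lemme 1.5]{Jouanolou}, there is a torsor $U_2\rightarrow U_1$ under a vector bundle with $U_2$ affine. All arcs of $U_1$ lift to $U_2$. The boundary components of $U_2$ correspond to those of $U_1$ and induce the same valuations.

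Apply Proposition \ref{model} to $U_2$. We obtain $W$ satisfying i and ii, so $[W/G]$ is a stacky resolution. Let $D$ be the component of $D_W$ which corresponds to $E$. The valuation $\ord_D|_{k(X)}$ is centered at the generic point of $E$, and takes the value $\ord_E(\fa)$ on $\fa$. It is therefore equal to $\ord_E$. So the map in iii is well defined and injective. It is surjective by Proposition \ref{easy}. Since $G$ is connected, the components of $D_W$ correspond bijectively to the exceptional divisors of $[W/G]$. $\Box$

\begin{Cor} \label{bij}
The Nash map is a bijection from the set of Nash components of $(X,B)$ onto the set of valuations which appear on every stacky resolution of $(X,B)$.
\end{Cor}
{\em Proof.} The Nash valuations appear on every stacky resolution, by Proposition \ref{easy}. No other valuation appears on the resolution of Theorem \ref{main}. $\Box$

The same proof works for any smaller class of stacky resolutions which contains those of Theorem \ref{main}. For instance, one may require the stack to be a quotient by a connected solvable group, or the preimage of $B$ to be a divisor.

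\section{Some consequences and questions}

The Nash valuations are the only constraint on the exceptional divisors of a stacky resolution. By a divisorial valuation we mean one of the form $q\ord_F$, where $F$ is a prime divisor over $X$ and $q\geq1$ is an integer.

\begin{Cor}
Let $\Sigma$ be a finite set of divisorial valuations centered in $B$. Then $\Sigma$ is the set of valuations appearing on some stacky resolution of $(X,B)$ if and only if it contains the Nash valuations.
\end{Cor}
{\em Proof.} The condition is necessary by Proposition \ref{easy}. Conversely, choose $Y$ so that every element of $\Sigma$ is $q\ord_F$ for a component $F$ of $\phi^{-1}(B)$. For each element which is not a Nash valuation, take an affine open subset of $Y$ whose boundary is a nonempty open part of $F$, defined by one equation, and adjoin a $q$-th root of that equation. Apply Proposition \ref{model} to the disjoint union of these charts and of the chart $U_2$ from the proof of Theorem \ref{main}. $\Box$

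The next consequence concerns only the ordinary resolution $Y$.

\begin{Cor} \label{tensor}
A section $\omega$ of $(\Omega^1)^{\otimes m}$ over $X-B$ extends to $Y$ if and only if it has no pole along any Nash divisor. In particular, if such a tensor has a pole along exactly one component $E$ of $\phi^{-1}(B)$, then $E$ is a Nash divisor.
\end{Cor}
{\em Proof.} Suppose that $\omega$ has no pole along the Nash divisors. The rational map $W\dashrightarrow Y$ sends the generic points of $D_W$ to generic points of Nash divisors. So $f^*\omega$ is regular in codimension one, and hence on all of $W$.

Let $E$ be any component of $\phi^{-1}(B)$. A geometric unramified extension of its boundary arc lifts to $W$. By Popescu's theorem there are a smooth, faithfully flat $\cO_{Y,E}$-algebra $A$ and an $X$-morphism $\Spec A\rightarrow W$. The pull-back of $\omega$ to $\Spec A$ is therefore regular. Since $\Omega^1_Y\otimes A$ is a direct summand of $\Omega^1_{A/k}$, the tensor $\omega$ is regular along $E$. $\Box$

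We close with some limits of the construction and the questions they raise. The resolution of Theorem \ref{main} is minimal only with regard to its exceptional divisors. It is not canonical, and it is in general neither separated nor Deligne--Mumford. The examples of \cite{IK} and \cite{JK} show that it cannot always be replaced by a variety. We do not know whether it can be chosen universally closed over $X$, or with an exceptional divisor having normal crossings. We also do not know whether $\dim G$ can be bounded in terms of $\dim X$ alone. Finally, Lemmas \ref{wedge} and \ref{jung} rely on tame ramification, so an extension to positive characteristic would need new arguments even where resolution of singularities is known.

\end{document}
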